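\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb, enumerate}
\usepackage[bookmarks=false]{hyperref}

\title[Measure equivalence to product groups]{The groups measure equivalent to a product of biexact or acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{examp}[thm]{Example}
\newtheorem{note}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cU}{{\mathcal U}}
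\newcommand{\Creg}{{\mathcal C}_{\rm reg}}
\newcommand{\Hb}{{\rm H}^2_{\rm b}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\hi}{{\widehat i}}
\newcommand{\hj}{{\widehat j}}

\begin{document}

\begin{abstract}
Let each of $\Gamma_1,\dots,\Gamma_n$ be nonamenable and biexact, or acylindrically hyperbolic. We prove that a countable group is measure equivalent to $\Gamma_1\times\dots\times\Gamma_n$ if and only if, up to finite index and finite kernel, it is a lattice in a product $G_1\times\dots\times G_n$ of locally compact groups with $G_i$ measure equivalent to $\Gamma_i$. Nothing is assumed about the group or about the coupling. As applications, we obtain a form of Monod and Shalom's orbit equivalence rigidity theorem with no mixing assumption, and a product rigidity theorem for product actions with no property (T) assumption.
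\end{abstract}

\maketitle

\section{Introduction}

A \emph{coupling} of two countable groups is a measure space with commuting measure preserving actions of the two groups, each having a fundamental domain of finite measure. Following Gromov \cite{Gr93}, groups that admit a coupling are called \emph{measure equivalent}. The motivating example is a pair of lattices in one locally compact group, and a basic problem is to describe all groups that are measure equivalent to a given group $\Gamma$. Furman \cite{Fu99a} solved it for lattices in higher rank simple Lie groups, and Kida \cite{Ki10} for mapping class groups. In both cases the answer consists, up to finite kernel, of the lattices in a single locally compact group attached to $\Gamma$.

The study of this problem for a product $\Gamma=\Gamma_1\times\dots\times\Gamma_n$ of negatively curved groups began with Monod and Shalom \cite{MS06}. They proved that a measure equivalence between two such products matches the factors. Sako \cite{Sa09} established the same for nonamenable biexact groups. All products of two i.c.c.\ groups that are measure equivalent to $\Gamma$ were then determined by Drimbe, Hoff and Ioana \cite{DHI19} for hyperbolic factors, and by Ding and Drimbe \cite[Theorem A]{DD25} for biexact factors; see also \cite{Dr23}.

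In these classification results the second group is assumed to be a direct product. The measure equivalence class of $\Gamma$ can be much larger. That of $\F_2\times\F_2$ contains $\PSL_2(\Z[\sqrt2])$, the groups $\PSL_2(\Z[1/p])$, and the simple groups of Burger and Mozes \cite{BM00}. Each of these is a lattice in a product of two locally compact groups, which change from one example to the next. Our main theorem says that every group in the class is of this kind. We call a homomorphism from a countable group to a locally compact group a \emph{lattice homomorphism} if its kernel is finite and its image is a lattice.

\begin{main}\label{A}
Let $\Gamma_1,\dots,\Gamma_n$ be countable groups, each of which is nonamenable and biexact, or acylindrically hyperbolic. For any countable group $\Lambda$ the following are equivalent.
\begin{enumerate}
\item $\Lambda$ is measure equivalent to $\Gamma_1\times\dots\times\Gamma_n$.
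\item There exist a finite index subgroup $\Lambda_0<\Lambda$, unimodular locally compact second countable groups $G_1,\dots,G_n$ with $G_i$ measure equivalent to $\Gamma_i$, and a lattice homomorphism $\Lambda_0\to G_1\times\dots\times G_n$.
\end{enumerate}
In {\rm (2)} one can arrange that $[\Lambda:\Lambda_0]\leq n!$ and that $\Lambda_0$ has dense image in each $G_i$.
\end{main}

Thus the measure equivalence class of the product is completely described by the classes of its factors among locally compact groups. To our knowledge this is new already for $\F_2\times\F_2$. It allows one to apply the structure theory of lattices to an arbitrary group in the class, as in the following alternative.

\begin{mcor}\label{B}
Let $\Lambda$ be measure equivalent to a product of $n\geq2$ acylindrically hyperbolic groups. Then some finite index subgroup of $\Lambda$ either has an infinite commensurated subgroup of infinite index, or maps with finite kernel onto an irreducible arithmetic lattice in a semisimple Lie group. If all the factors equal $\F_2$, this Lie group is $\PSL_2(\R)^n$.
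\end{mcor}

The difficulty in Theorem \ref{A} is that there is no candidate for $G_i$. It depends on $\Lambda$, about which nothing is known, and it has to be built from the coupling. We do this by a construction that applies to any normal subgroup which is preserved by self-couplings. Below, $\preccurlyeq$ is the intertwining relation of \cite{Sa09}, recalled in Section \ref{sec:ME}.

\begin{main}\label{C}
Let $N$ be a normal subgroup of a countable group $\Gamma$ such that $N\preccurlyeq_\Sigma N$ for every self-coupling $\Sigma$ of $\Gamma$. Then every countable group measure equivalent to $\Gamma$ has a homomorphism with dense image into a unimodular locally compact second countable group that is measure equivalent to $\Gamma/N$.
\end{main}

We turn to orbit equivalence. Call a probability measure preserving (p.m.p.) action of $\Gamma_1\times\dots\times\Gamma_n$ \emph{irreducible} if $\prod_{j\neq i}\Gamma_j$ acts ergodically for every $i$. Monod and Shalom \cite[Theorem 1.9]{MS06} proved, for torsion-free groups, that if every factor acts ergodically, then an orbit equivalence with a \emph{mildly mixing} action of another group forces conjugacy. Their conclusion fails without an assumption on the second action. Indeed, if $\Gamma_i<G_i$ and $\Lambda<G=\prod_iG_i$ are lattices, then $\Gamma\actson G/\Lambda$ is stably orbit equivalent to the action of $\Lambda$ on $\Gamma\bs G$. We show that quotients of the form $G/\Lambda$ account for every such failure. This is the analogue for products of Furman's theorem on higher rank lattices \cite{Fu99b}.

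\begin{main}\label{D}
Let $\Gamma=\Gamma_1\times\dots\times\Gamma_n$ be a product of $n\geq2$ acylindrically hyperbolic groups and let $\Gamma\actson X$ be a free irreducible p.m.p.\ action. Let $\Lambda\actson Y$ be any free ergodic p.m.p.\ action that is stably orbit equivalent to it.

Then $\Lambda\actson Y$ is induced from an action $\Lambda_0\actson Y_0$ of a finite index subgroup with the following property. There exist locally compact groups $G_i$ with trivial amenable radical, lattice homomorphisms $\pi_i:\Gamma_i\to G_i$ and $\rho:\Lambda_0\to G=\prod_iG_i$, and a $\Gamma$-equivariant Borel map $f:X\to G/\rho(\Lambda_0)$ such that $\Lambda_0\actson\ker\rho\bs Y_0$ is conjugate to the action by right translations on
$$\Gamma\bs\{(x,g)\in X\times G\mid f(x)=g\rho(\Lambda_0)\}.$$
\end{main}

When $G$ is discrete, the two actions are virtually conjugate. This gives superrigidity statements.

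\begin{mcor}\label{E}
Let $\Gamma\actson X$ be as in Theorem \ref{D} and assume one of the following.
\begin{enumerate}
\item No $\Gamma_i$ has a lattice homomorphism into a nondiscrete locally compact group with trivial amenable radical.
\item $\Gamma$ is finitely generated and the action is compact.
\end{enumerate}
Then every free ergodic p.m.p.\ action $\Lambda\actson Y$ that is stably orbit equivalent to $\Gamma\actson X$ is virtually conjugate to it. If the groups $\Gamma_i$ are hyperbolic, it suffices to assume that $L^\infty(Y)\rtimes\Lambda$ is stably isomorphic to $L^\infty(X)\rtimes\Gamma$.
\end{mcor}

\begin{examp}
By \cite[Theorem E]{BFS20}, condition (1) holds for fundamental groups of sufficiently pinched Gromov--Thurston manifolds of dimension at least $5$. So \emph{every} free irreducible action of a product of such groups is virtually W$^*$-superrigid. Condition (2) holds for the left-right action $\F_2\times\F_2\actson{\rm SO}(3)$ given by any two embeddings of $\F_2$ in ${\rm SO}(3)$. Superrigidity of left-right actions was proved in \cite{GITD19} under a strong ergodicity assumption.
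\end{examp}

Our last result concerns product actions. It was proved by Drimbe \cite{Dr20} for hyperbolic groups with property (T), and by Ding and Drimbe \cite[Theorem D]{DD25} for biexact groups with property (T). In those cases $\Lambda$ has property (T) by \cite{Fu99a} and is therefore finitely generated, so both results are contained in the next one, which also covers free groups.

\begin{main}\label{F}
Let $\Gamma_1,\dots,\Gamma_n$ be as in Theorem \ref{A} and let $\Gamma_i\actson X_i$ be free ergodic p.m.p.\ actions. Suppose that the product action $\prod_i\Gamma_i\actson\prod_iX_i$ is stably orbit equivalent to a free ergodic p.m.p.\ action $\Lambda\actson Y$ of a finitely generated i.c.c.\ group.

Then there are a finite index subgroup $\Lambda_1\times\dots\times\Lambda_n<\Lambda$ and free ergodic p.m.p.\ actions $\Lambda_i\actson Y_i$, stably orbit equivalent to $\Gamma_i\actson X_i$, whose product induces $\Lambda\actson Y$.
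\end{main}

We now describe the method. As in \cite{Fu99a,MS06}, we compose a coupling $\Omega$ of $\Gamma$ and $\Lambda$ with its inverse. The resulting self-coupling of $\Gamma$ preserves the factors up to a permutation. That step is essentially due to Monod and Shalom and to Sako. We then read the preservation of a normal subgroup $N$ as a property of the infinite measure preserving action of $\Lambda$ on $Z=N\bs\Omega$: the space $Z\times Z$ is covered by invariant sets whose sections have finite measure. The main new point, Theorem \ref{thm:model}, is that an integral operator built from these sets cuts out a subrepresentation of $L^2(Z)$ on which the closure of $\Lambda$ is \emph{locally compact}.

Two classical constructions are special cases of this idea. For finite measure, invariant kernels produce the Kronecker factor, see \cite{Ma64}. For $Z=\Lambda/\Delta$ with $\Delta$ commensurated, one has the completion of Schlichting \cite{Sc80}. Locally compact groups arise in a similar spirit from approximate subgroups \cite{Hr12} and from quasi-actions \cite{KL09,Mar22}, but we use no result from these works.

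\medskip
{\bf Organization of the paper.}
Section \ref{sec:prelim} fixes terminology and states the results we quote. In Section \ref{sec:model} we construct the locally compact groups and prove Theorem \ref{C}. Theorem \ref{A} and Corollary \ref{B} are proved in Section \ref{sec:A}, and the results on orbit equivalence in Section \ref{sec:OE}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Terminology}
Measure spaces are standard, $\sigma$-finite and nonzero, and actions on them preserve the measure. Locally compact groups are second countable, and acylindrically hyperbolic groups are countable. Identities between sets or maps are understood modulo null sets. When the acting group is countable, we make them exact by discarding an invariant null set. A \emph{fundamental domain} for a countable group $\Gamma$ is a Borel set $Y$ such that the sets $\gamma Y$, $\gamma\in\Gamma$, partition the space. The quotient space is given the measure of $Y$, and we often identify the two. For a product $\prod_i\Gamma_i$ we write $\Gamma_\hi=\prod_{j\neq i}\Gamma_j$.

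An action $\Lambda\actson Y$ is \emph{induced} from $\Lambda_0\actson Y_0$ if $Y$ is the disjoint union of the sets $\lambda Y_0$, $\lambda\in\Lambda/\Lambda_0$. Two ergodic p.m.p.\ actions are \emph{virtually conjugate} if they are induced from actions $\Gamma'\actson X'$ and $\Lambda'\actson Y'$ for which $\Gamma'/F\actson F\bs X'$ and $\Lambda'/F'\actson F'\bs Y'$ are conjugate, for some finite normal subgroups $F$ and $F'$. The \emph{FC-center} of a group is the amenable normal subgroup formed by the elements with finite conjugacy class.

A vector in a unitary representation is \emph{almost periodic} if its orbit is totally bounded. These vectors form a closed invariant subspace, on which the image of the group is relatively compact in the strong topology. A p.m.p.\ action on $X$ is \emph{compact} if all of $L^2(X)$ is almost periodic.

\begin{lem}\label{lem:support}
If a unitary representation on a separable Hilbert space preserves a finite Borel measure, then every vector in the support of the measure is almost periodic.
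\end{lem}
\begin{proof}
The balls of radius $\eps$ centered on the orbit all have the same positive measure, so a disjoint family of them is finite.
\end{proof}

\subsection{Measure equivalence and intertwining}\label{sec:ME}
For a coupling $(\Omega,m)$ of $\Gamma$ and $\Lambda$ we put $X=\Lambda\bs\Omega$ and $Y=\Gamma\bs\Omega$. Free ergodic p.m.p.\ actions of $\Gamma$ and $\Lambda$ are stably orbit equivalent if and only if they are of the form $\Gamma\actson X$ and $\Lambda\actson Y$ for an ergodic coupling \cite[Theorem 3.3]{Fu99b}.

A countable group $Q$ and a unimodular locally compact group $G$ are \emph{measure equivalent} if there are a finite measure space $T$ and an action of $Q$ on $G\times T$ which commutes with left translation by $G$ and has a fundamental domain of finite measure, see \cite{BFS13}. Then $Q$ is measure equivalent to every lattice in $G$.

Let $\Sigma$ be a self-coupling of $\Gamma$ and let $N,N'$ be normal subgroups of the first and second copy of $\Gamma$. Consider the $N\times N'$-invariant subsets of $\Sigma$ whose image in $N'\bs\Sigma$ has finite measure, and let $\Sigma(N,N')$ be their essential union. By normality, $\Sigma(N,N')$ is $\Gamma\times\Gamma$-invariant. As in \cite{Sa09}, we write $N\preccurlyeq_\Sigma N'$ if it is not null.

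Call a measurable set $E\subset Z\times Z'$ \emph{thin} if the sections $E_z=\{z'\mid(z,z')\in E\}$ have essentially bounded measure.

\begin{lem}\label{lem:dictionary}
Let $\Omega$ be a coupling of $\Gamma$ and $\Lambda$. Then $\Sigma=\Lambda\bs(\Omega\times\Omega)$ is a self-coupling of $\Gamma$. The set $\Sigma(N,N')$ has the same preimage in $\Omega\times\Omega$ as the essential union of all thin $\Lambda$-invariant subsets of $(N\bs\Omega)\times(N'\bs\Omega)$.
\end{lem}
\begin{proof}
Both $X\times\Omega$ and $\Omega\times X$ are fundamental domains for the diagonal action of $\Lambda$, which gives the first assertion. The $N\times N'$-invariant subsets of $\Sigma$ correspond to the $\Lambda$-invariant sets $E\subset(N\bs\Omega)\times(N'\bs\Omega)$, and the image of such a subset in $N'\bs\Sigma$ has measure $\int_Xm(E_{Nx})\,dm(x)$. This is finite if $E$ is thin. Conversely, if it is finite, then the $\Lambda$-invariant function $z\mapsto m(E_z)$ is finite a.e., so $E$ is a countable union of thin invariant sets.
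\end{proof}

\subsection{Biexact groups and the class $\Creg$}
All we need to know about a biexact group $\Gamma$ is that there is a map $\eta:\Gamma\to\Prob(\Gamma)$ with
\begin{equation}\label{eq:biexact}
\lim_{g\to\infty}\|\eta(agb)-a\eta(g)\|_1=0\quad\text{for all }a,b\in\Gamma,
\end{equation}
see \cite[Section 15.1]{BO08}. All we need to know about an acylindrically hyperbolic group is that it lies in the class $\Creg$ of \cite{MS06}, meaning that $\Hb(\Gamma,\ell^2\Gamma)\neq0$ \cite{Ha08,HO13}. Such groups are nonamenable. All our results hold with $\Creg$ in place of the class of acylindrically hyperbolic groups.

\begin{thm}\label{thm:MS}
All unitary representations below are on separable Hilbert spaces and all groups are countable.
\begin{enumerate}
\item {\rm\cite[Theorem 4.4]{MS06}} Let $\Sigma$ be a coupling of $\Lambda$ and $\Gamma$, and let $N\lhd\Gamma$. Then $\Hb(\Gamma,\ell^2(\Gamma/N))$ embeds in $\Hb(\Lambda,L^2(N\bs\Sigma))$.
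\item {\rm\cite{BM02}, \cite[Section 3]{MS06}} For a unitary representation $\cH$ of $\Gamma=\prod_{i=1}^n\Gamma_i$ we have $\Hb(\Gamma,\cH)\cong\bigoplus_i\Hb(\Gamma_i,\cH^{\Gamma_\hi})$.
\end{enumerate}
\end{thm}

\subsection{Locally compact groups}\label{sec:lc}
A continuous action of a locally compact group $G$ on a Polish space $W$ is \emph{proper} if $\{g\mid gL\cap L\neq\emptyset\}$ is compact for every compact $L\subset W$. Then stabilizers are compact and orbits are closed. Hence $G\bs W$ is a standard Borel space and the quotient map has a Borel section. For $w,w'$ in one orbit, the set $\{g\mid gw'=w\}$ is a coset of a compact group, and we let $\kappa(w,w')\in\Prob(G)$ be its Haar probability measure. The map $\kappa$ is Borel, and
\begin{equation}\label{eq:kappa}
\kappa(aw,bw')=a\,\kappa(w,w')\,b^{-1},\qquad\kappa(\gamma w,\gamma w')=\kappa(w,w')
\end{equation}
for all $a,b\in G$ and all bijections $\gamma$ of $W$ commuting with $G$.

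We use the following standard facts freely. A $\sigma$-finite measure on $G\times T$ that is invariant under left translations is the product of Haar measure and a $\sigma$-finite measure on $T$. If $\Delta<G$ is a lattice, then $\Delta$ is a lattice in every closed subgroup containing it, and $\Delta\cap O$ is a lattice in every open subgroup $O$. If $\Delta$ is finitely generated, then $G$ is compactly generated.

\begin{thm}\label{thm:radical}
Let $G$ be a locally compact group with trivial amenable radical.
\begin{enumerate}
\item {\rm\cite{BDL16}} A conjugation invariant probability measure on the closed amenable subgroups of $G$ is concentrated on the trivial subgroup.
\item {\rm\cite[Theorem 3.3.3]{BM02}} An open subgroup of finite index in $G$ is the direct product of a connected center-free semisimple Lie group without compact factors and a totally disconnected group.
\end{enumerate}
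\end{thm}

\section{Locally compact models in measure equivalence}\label{sec:model}

In this section $\Omega$ is a coupling of arbitrary countable groups $\Gamma$ and $\Lambda$, and $N\lhd\Gamma$. We put $Q=\Gamma/N$ and $Z=N\bs\Omega$, and we denote the measure on $Z$ by $m$ as well. The groups $Q$ and $\Lambda$ have commuting actions on $Z$, and $Y$ is a fundamental domain for $Q$.

\begin{defn}
The action $\Lambda\actson Z$ is \emph{commensurating} if $Z\times Z$ is a countable union of thin $\Lambda$-invariant sets. A subset $S\subset\Lambda$ is \emph{tight} on $Z$ if for every $C\subset Z$ of finite measure and every $\eps>0$ there is $C'\subset Z$ of finite measure with $m(\lambda C\setminus C')<\eps$ for all $\lambda\in S$.
\end{defn}

\begin{defn}
A \emph{model} for $Z$ consists of
\begin{itemize}
\item a locally compact group $G$ and a homomorphism $\rho:\Lambda\to G$ with dense image;
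\item a Polish space $W$ with a proper continuous action of $G$ and a commuting Borel action of $Q$;
\item a $Q\times\Lambda$-equivariant Borel map $\Phi:Z\to W$ such that $m_W=\Phi_*m$ is locally finite.
\end{itemize}
The model is \emph{faithful} if only the identity of $G$ acts trivially $m_W$-a.e.
\end{defn}

\subsection{Construction of a model}

\begin{thm}\label{thm:model}
If $\Lambda\actson Z$ is commensurating, then $Z$ has a faithful model.
\end{thm}
\begin{proof}
Write $Z\times Z$ as an increasing union of thin invariant sets $E_r$, $r\geq1$. After intersecting each $E_r$ with its flip, we may assume that it is symmetric. Choose $c_r\geq1$ bounding the measures of the sections of $E_r$, and put
$$k=\sum_{r\geq1}2^{-r}c_r^{-1}1_{E_r}.$$
Then $k$ is symmetric and $\Lambda$-invariant, $0<k\leq1$, and $\int k(z,z')\,dm(z')\leq1$. Let $\lambda\mapsto u_\lambda$ be the Koopman representation on $L^2(Z)$. The vectors $F(z)=k(z,\cdot)\in L^2(Z)$ satisfy $0<\|F(z)\|\leq1$ and $F(\lambda z)=u_\lambda F(z)$. By Schur's test,
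$$(A\xi)(z)=\langle\xi,F(z)\rangle$$
defines a self-adjoint contraction $A$ on $L^2(Z)$. It commutes with every $u_\lambda$, and $1_CA$ is Hilbert--Schmidt whenever $m(C)<\infty$.

Let $\cH=(\ker A)^\perp$. This is the closure of the range of $A$, and also the smallest closed subspace containing almost every $F(z)$. Put $\rho(\lambda)=u_\lambda|_\cH$, and let $G$ be the closure of $\rho(\Lambda)$ in the Polish group $\cU(\cH)$.

\medskip
{\bf Claim.} {\it Let $m(B)<\infty$ and $\delta>0$. Then $S=\{\lambda\mid m(\lambda B\cap B)\geq\delta\}$ is tight, and $\rho(S)$ is relatively compact in $G$.}
\medskip

Let $m(C)<\infty$ and $\eps>0$. Choose $r$ such that $(B\times C)\setminus E_r$ has measure less than $\eps\delta/2$. The set $E_r\cap(B\times Z)$ has finite measure, so there is $C'$ of finite measure such that $E_r\cap(B\times(Z\setminus C'))$ has measure less than $\eps\delta/2$. Since $E_r$ is invariant,
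$$(\lambda B\cap B)\times(\lambda C\setminus C')\ \subset\ \lambda\big((B\times C)\setminus E_r\big)\ \cup\ \big(E_r\cap(B\times(Z\setminus C'))\big).$$
For $\lambda\in S$ this gives $\delta\,m(\lambda C\setminus C')<\eps\delta$. So $S$ is tight.

By approximation with bounded functions whose support has finite measure, for every $\xi\in L^2(Z)$ and $\eps>0$ there is $C'$ of finite measure with $\|1_{Z\setminus C'}u_\lambda\xi\|<\eps$ for all $\lambda\in S$. If $\xi=A\zeta$, then the vectors $1_{C'}u_\lambda\xi=1_{C'}Au_\lambda\zeta$ lie in a compact set. Hence $\rho(S)\xi$ is totally bounded for $\xi$ in the range of $A$, and therefore for all $\xi\in\cH$. As $S=S^{-1}$, every sequence in $\rho(S)$ has a subsequence which converges strongly together with its adjoints. The limit is unitary, and the claim follows.

\medskip
Now take $\xi,\zeta\in\cH$ and $\eps>0$, and consider the open set
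$$U=\{g\in G\mid|\langle g\xi,\zeta\rangle|>\eps\}.$$
Approximating $\xi$ and $\zeta$ by bounded functions supported on a set $B$ of finite measure, we see that $\rho^{-1}(U)$ is contained in a set $S$ as in the claim. Since $\rho(\Lambda)$ is dense, $U$ lies in the closure of $\rho(S)$ and is relatively compact. Taking for $\xi=\zeta$ a unit vector and $\eps=1/2$ shows that $G$ is locally compact. The general case shows that the matrix coefficients of $\cH$ vanish at infinity, so $G$ acts properly on $\cH\setminus\{0\}$.

Let $W=(\cH\setminus\{0\})^Q$, where $G$ acts diagonally and $Q$ acts by the shift, and put $\Phi(z)=(F(q^{-1}z))_{q\in Q}$. This map is equivariant and $G$ acts properly on $W$. The open sets $\{w\mid|\langle\xi,w_e\rangle|>1\}$, for $\xi\in\cH$, cover $W$ and have $m_W$-measure at most $\|A\xi\|^2$. So $m_W$ is locally finite. Finally, an element of $G$ that fixes almost every $F(z)$ is the identity on $\cH$.
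\end{proof}

\begin{rem}\label{rem:modify}
A model can be modified in two ways. If $K\lhd G$ is compact, then $G/K$ and $K\bs W$ give another model. If $x:Z\to X'$ is a $\Lambda$-invariant $Q$-equivariant map to a standard Borel $Q$-space, then $(\Phi,x):Z\to W\times X'$ gives another model, where $X'$ has any compatible Polish topology and the trivial action of $G$.
\end{rem}

\subsection{From a model to a measure equivalence}

\begin{prop}\label{prop:model}
Every model has the following properties.
\begin{enumerate}
\item The measure $m_W$ is $G$-invariant.
\item There is a nonnegative $p\in L^1(m_W)$ with $\sum_{q\in Q}p(qw)=1$ a.e. For every $Q$-invariant Borel function $h\geq0$ on $W$ and every $g\in G$,
$$\int_Yh\circ\Phi\,dm=\int_Wh(w)p(w)\,dm_W(w)=\int_Wh(gw)p(w)\,dm_W(w).$$
\item If $L\subset G$ is compact, then $\rho^{-1}(L)$ is tight on $Z$.
\item The group $G$ is unimodular and measure equivalent to $Q$.
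\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\rho(\lambda_k)\to g$ and let $U\subset W$ be open. By Fatou's lemma,
$$m_W(g^{-1}U)\leq\liminf_km_W(\rho(\lambda_k)^{-1}U)=m_W(U).$$
Applying this to $g^{-1}$ and $g^{-1}U$ gives equality. A locally finite measure on a Polish space is determined by its values on open sets.

(2) Let $p$ be the density of $\Phi_*(m|_Y)$ with respect to $m_W$. Only the last equality needs proof. The function $p'=p(g^{-1}\,\cdot)$ also satisfies $\sum_qp'(qw)=1$, so
$$\int hp'=\sum_q\int h\,p'\,p(q\,\cdot)=\sum_q\int h\,p'(q^{-1}\,\cdot)\,p=\int hp.$$

(3) Given $C$ and $\eps$, choose a compact set $M\subset W$ with $m(C\setminus\Phi^{-1}(M))<\eps$, and take $C'=\Phi^{-1}(LM)$.

(4) Let $V$ be a compact metrizable $Q\times G$-space with an invariant probability measure for which the action is essentially free, see \cite[Proposition 1.2]{AEG94}. Let $V_0$ be its free part and put $W'=W\times V_0$, with the diagonal actions and the product measure. In almost every $Q$-orbit of $W'$, the function $p$ attains its maximum at finitely many points. Selecting one of them in a Borel way gives a fundamental domain for $Q$, whose measure is $\int p\,dm_W<\infty$.

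The action of $G$ on $W\times V$ is proper and its restriction to $W'$ is free. So $W'\cong G\times T$, with measure the product of a left Haar measure and a $\sigma$-finite measure $\nu$. In these coordinates $q(g,t)=(g\beta(q,t)^{-1},qt)$ for a Borel map $\beta:Q\times T\to G$.

The composition $\Omega\times V_0\to W'\to T$ is $\Lambda$-invariant and $\Gamma$-equivariant. The space $\Lambda\bs(\Omega\times V_0)$ has finite $\Gamma$-invariant measure. Its image $\nu_0$ on $T$ is therefore finite and $Q$-invariant, and it has the same null sets as $\nu$. Write $\nu=\varphi\nu_0$ and let $\Delta_G$ be the modular function. Since $Q$ preserves the measure on $W'$, we have $\varphi(qt)=\Delta_G(\beta(q,t))\varphi(t)$. Hence $\theta(g,t)=\Delta_G(g)\varphi(t)$ is a $Q$-invariant function, and $\theta(gw)=\Delta_G(g)\theta(w)$. By the computation in (2), the distribution of $\theta$ on $Q\bs W'$ is a finite measure on $(0,\infty)$ that is invariant under multiplication by $\Delta_G(G)$. This forces $\Delta_G=1$.

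It follows that $\varphi$ is $Q$-invariant. For large $c$, the set $T_c=\{\varphi\leq c\}$ is $Q$-invariant and $0<\nu(T_c)<\infty$. The space $G\times T_c$ shows that $G$ is measure equivalent to $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\Omega$ be a coupling of $\Gamma$ and $\Lambda$, and let $\Sigma=\Lambda\bs(\Omega\times\Omega)$. If the complement of $\Sigma(N,N)$ were not null, it would be a self-coupling violating the hypothesis. By Lemma \ref{lem:dictionary}, $\Lambda\actson N\bs\Omega$ is commensurating. Now apply Theorem \ref{thm:model} and Proposition \ref{prop:model}(4).
\end{proof}

\section{Proofs of Theorem \ref{A} and Corollary \ref{B}}\label{sec:A}

From now on $\Gamma=\Gamma_1\times\dots\times\Gamma_n$, where each $\Gamma_i$ is nonamenable and biexact or belongs to $\Creg$.

\subsection{Self-couplings of products}
The next proposition is the only place in the proof of Theorem \ref{A} where the assumption on the factors is used. It combines arguments from \cite{MS06} and \cite{Sa09}. We give the proof because we need mixed products and nonergodic couplings.

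\begin{prop}\label{prop:factors}
For every self-coupling $\Sigma$ of $\Gamma$ there is a $\Gamma\times\Gamma$-invariant measurable map $\sigma:\Sigma\to S_n$ such that $\Sigma(\Gamma_\hi,\Gamma_\hj)=\{s\mid\sigma(s)(i)=j\}$ for all $i,j$.
\end{prop}
\begin{proof}
After splitting $\Sigma$ into finitely many invariant pieces, we may assume that each $\Sigma(\Gamma_\hi,\Gamma_\hj)$ is null or conull. Write $i\to j$ if it is conull. It suffices to show that each $j$ has at most one such $i$, and that each $i$ has at least one such $j$.

Let $D$ be a fundamental domain for the second copy of $\Gamma$, normalized to have measure one. Identify $\Sigma$ with $D\times\Gamma$ so that the second copy acts by right translations and the first by $a(x,\gamma)=(ax,c(a,x)\gamma)$, for a cocycle $c=(c_1,\dots,c_n)$. Then $i\to j$ means that $D\times\Gamma_j$ is an increasing union of $\Gamma_\hi$-invariant sets of finite measure. In that case $D\times\{e\}$ is almost contained in one of these sets, which in turn is almost contained in $D\times F$ for a finite set $F$. So the distributions of $c_j(b,\cdot)$, for $b\in\Gamma_\hi$, form a tight family of probability measures on $\Gamma_j$.

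Suppose that $i\to j$ and $l\to j$ with $i\neq l$. As $\Gamma=\Gamma_\hi\Gamma_{\widehat l}$, the cocycle identity shows that the distributions of $c_j(b,\cdot)$, for $b\in\Gamma$, are tight. The closed convex hull of the orbit of $1_{D\times\{e\}}$ in $L^2(D\times\Gamma_j)$ then does not contain $0$. Its vector of minimal norm is invariant, and a level set of this vector is a set $E\subset D\times\Gamma_j$ of finite positive measure that is invariant under the first copy of $\Gamma$. Almost every point lies in only finitely many right translates $E\gamma$, $\gamma\in\Gamma_j$. On the other hand, these translates define infinitely many sets of one and the same positive measure in the quotient of $\Sigma$ by the first copy of $\Gamma$. That quotient has finite measure, which is a contradiction.

Suppose now that, for some $i$, there is no $j$ with $i\to j$. We claim that for every $j$ there are measurable maps $\eta^j_k:D\to\Prob(\Gamma_j)$ with
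\begin{equation}\label{eq:reiter}
\lim_{k\to\infty}\int_D\|\eta^j_k(ax)-c_j(a,x)\eta^j_k(x)\|_1\,dx=0\quad\text{for all }a\in\Gamma_i.
\end{equation}

First let $\Gamma_j\in\Creg$. Since $\Gamma_j$ is a retract of $\Gamma$, we have $\Hb(\Gamma,\ell^2\Gamma_j)\neq0$. By Theorem \ref{thm:MS}, $L^2(D\times\Gamma_j)$ has a nonzero $\Gamma_{\widehat l}$-invariant vector for some $l$. Thus $l\to j$, so $l\neq i$, and $D\times\Gamma_j$ is an increasing union of $\Gamma_i$-invariant sets of finite measure. Take the first of them that has a nonempty fiber over $x$, and let $\eta_k^j(x)$ be the uniform measure on this finite fiber. This map is exactly $\Gamma_i$-equivariant.

Next let $\Gamma_j$ be biexact, with $\eta$ as in \eqref{eq:biexact}. There is no nonzero $\Gamma_\hi$-invariant vector in $L^2(D\times\Gamma_j)$, so $0$ lies in the closed convex hull of the $\Gamma_\hi$-orbit of $1_{D\times\{e\}}$. Hence there are $b_k\in\Gamma_\hi$ with $c_j(b_k,\cdot)\to\infty$ in measure. Put $\eta^j_k(x)=\eta(c_j(b_k,x)^{-1})$. Every $a\in\Gamma_i$ commutes with $b_k$, so
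$$c_j(b_k,ax)^{-1}=c_j(a,x)\,c_j(b_k,x)^{-1}\,c_j(a,b_kx)^{-1}.$$
The distributions of the two outer factors do not depend on $k$. Therefore \eqref{eq:biexact} gives \eqref{eq:reiter}.

The functions $(x,\gamma)\mapsto\prod_j\eta^j_k(x)(\gamma_j)$ are asymptotically $\Gamma_i$-invariant probability densities on $\Sigma$. Since $\Gamma_i$ has a fundamental domain in $\Sigma$, they push forward to asymptotically invariant probability measures on $\Gamma_i$. This contradicts nonamenability.
\end{proof}

\begin{lem}\label{lem:reduction}
Every ergodic coupling $\Omega$ of $\Gamma$ and $\Lambda$ is induced from an ergodic coupling $\Omega_0$ of $\Gamma$ and a subgroup $\Lambda_0<\Lambda$ of index at most $n!$, such that $\Lambda_0\actson\Gamma_\hi\bs\Omega_0$ is commensurating for every $i$.
\end{lem}
\begin{proof}
Put $Z_i=\Gamma_\hi\bs\Omega$, and let $D_{ij}$ be the essential union of the thin $\Lambda$-invariant subsets of $Z_i\times Z_j$. By Lemma \ref{lem:dictionary} and Proposition \ref{prop:factors}, there is a $\Lambda$-invariant map $\sigma:Y\times Y\to S_n$ such that $D_{ij}$ is the preimage of $\{(y,y')\mid\sigma(y,y')(i)=j\}$.

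Let $E\subset Z_i\times Z_j$ and $E'\subset Z_j\times Z_l$ be thin and invariant. The function
$$h(z,z'')=\int1_E(z,z')1_{E'}(z',z'')\,dm(z')$$
is invariant, and its integral in $z''$ is bounded. So $\{h>\eps\}$ is thin for every $\eps>0$, and $\{h>0\}\subset D_{il}$. By Fubini's theorem, $h(z,z'')>0$ for almost every triple with $(z,z')\in E$ and $(z',z'')\in E'$. Consequently
$$\sigma(y,y'')=\sigma(y',y'')\sigma(y,y')\quad\text{a.e.}$$
Put $s=\sigma(y_0,\cdot)$ for a generic $y_0$. Then $\sigma(y,y')$ is the identity if and only if $s(y)=s(y')$. As $\sigma$ is invariant, $\Lambda$ permutes the non-null level sets of $s$, and it does so transitively by ergodicity. Let $Y_0$ be one of them, $\Lambda_0$ its stabilizer, and $\Omega_0$ its preimage in $\Omega$. Then $(\Gamma_\hi\bs\Omega_0)^2\subset D_{ii}$ for every $i$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

\begin{note}\label{notation}
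Let $\Omega$ be an ergodic coupling of $\Gamma$ and $\Lambda$, and let $(G_i,\rho_i,W_i,\Phi_i)$ be a model for $Z_i=\Gamma_\hi\bs\Omega$, for each $i$. By Lemma \ref{lem:reduction} and Theorem \ref{thm:model}, faithful models exist after replacing $(\Lambda,\Omega)$ by $(\Lambda_0,\Omega_0)$. This replacement does not change $\Gamma\actson X$.

Let $m_i$ be the measure on $W_i$ and let $p_i$ be the function from Proposition \ref{prop:model}(2). We view $\Phi_i$ as a map on $\Omega$ and put
$$G=\prod_iG_i,\qquad\rho=(\rho_i)_i,\qquad W=\prod_iW_i,\qquad\Phi=(\Phi_i)_i:\Omega\to W.$$
The map $\Phi$ is $\Gamma\times\Lambda$-equivariant.
\end{note}

The proof of the next theorem does not compare $\Phi_*m$ with $\bigotimes_im_i$, which need not be equivalent to it. It compares only their images on the space of $G$-orbits.

\begin{thm}\label{thm:lattice}
In the setting of Notation \ref{notation}, $\rho:\Lambda\to G$ is a lattice homomorphism.
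\end{thm}
\begin{proof}
Let $L\subset G$ be compact and $S=\rho^{-1}(L)$. By Proposition \ref{prop:model}(3), $S$ is tight on every $Z_i$. So there are finite sets $F_i\subset\Gamma_i$ such that, in $\Omega$,
$$m(\lambda Y\setminus F_i\Gamma_\hi Y)<m(Y)/2n\quad\text{for all }\lambda\in S.$$
With $F=\prod_iF_i$ we get $m(\lambda Y\cap FY)>m(Y)/2$ for all $\lambda\in S$. Since $L^2(\Omega)$ is a multiple of the regular representation of $\Lambda$, the set $S$ is finite. Thus $\rho$ has finite kernel and discrete image.

It remains to find a finite invariant measure on $G/\rho(\Lambda)$. Put $T_i=G_i\bs W_i$ and $T=\prod_iT_i$, and let $t:W\to T$ be the quotient map. Let $\mu$ be the normalized measure on $X$. The map $t\circ\Phi$ descends to a $\Gamma$-equivariant map $X\to T$. Denote the image of $\mu$ by $\nu$ and its marginals by $\nu_i$. A set is $\nu_i$-null if and only if its preimage in $W_i$ is $m_i$-null.

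The group $\Gamma_i$ is ergodic on $(T_i,\nu_i)$ and acts trivially on the other $T_j$. Therefore, for bounded functions $f_j$ on $T_j$, the integral $\int f_1\otimes\dots\otimes f_n\,d\nu$ does not change when $f_i$ is replaced by an element of the $L^2$-closed convex hull of its $\Gamma_i$-orbit. In particular $f_i$ may be replaced by its mean. Hence $\nu=\bigotimes_i\nu_i$.

Disintegrate $\mu=\int_T\mu_s\,d\nu(s)$, so that $\mu_{\gamma s}=\gamma_*\mu_s$ for a.e.\ $s$. If $x=\Lambda\omega\in X$ lies over $t(w)$, let $\bar\kappa(w,x)$ be the image of $\kappa(w,\Phi(\omega))$ in $G/\rho(\Lambda)$. By \eqref{eq:kappa}, it does not depend on the choice of $\omega$. Define
$$\Theta(w)=\int_X\bar\kappa(w,x)\,d\mu_{t(w)}(x)\in\Prob(G/\rho(\Lambda)).$$
This makes sense whenever $t(w)$ lies in a certain $\Gamma$-invariant $\nu$-conull set. Since $\nu=\bigotimes_i\nu_i$, it makes sense for $\bigotimes_im_i$-almost every $w$. By \eqref{eq:kappa},
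$$\Theta(gw)=g\Theta(w)\quad\text{and}\quad\Theta(\gamma w)=\Theta(w)\qquad\text{for all }g\in G,\ \gamma\in\Gamma.$$
The function $p=\bigotimes_ip_i$ is integrable and satisfies $\sum_{\gamma\in\Gamma}p(\gamma w)=1$ a.e. The computation in Proposition \ref{prop:model}(2) now shows that the finite nonzero measure
$$\int_W\Theta(w)\,p(w)\,d(m_1\otimes\dots\otimes m_n)(w)$$
is $G$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Assume (1). By ergodic decomposition there is an ergodic coupling. Lemma \ref{lem:reduction} and Theorem \ref{thm:model} provide $\Lambda_0$ and the groups $G_i$. These are unimodular and measure equivalent to the $\Gamma_i$ by Proposition \ref{prop:model}(4). Theorem \ref{thm:lattice} gives (2), with the additional properties.

Assume (2). Taking the product of the $n$ couplings shows that $\Gamma$ is measure equivalent to $\prod_iG_i$, and hence to the image of $\Lambda_0$. Finite index and finite kernel do not affect the measure equivalence class, so (1) holds.
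\end{proof}

\subsection{Proof of Corollary \ref{B}}
For discrete $G$, the following lemma is contained in \cite{MS06}.

\begin{lem}\label{lem:radical}
If a unimodular locally compact group $G$ is measure equivalent to a group $Q\in\Creg$, then the amenable radical $R$ of $G$ is compact.
\end{lem}
\begin{proof}
Suppose that $R$ is not compact. Let $\alpha:Q^3\to\ell^2Q$ be a bounded equivariant homogeneous cocycle, extended multilinearly to $\Prob(Q)^3$. We show that it has a bounded equivariant primitive.

Let $\Sigma=G\times T$ be a coupling, where $T$ is a probability space, and let $\chi:\Sigma\to Q$ be a $Q$-equivariant Borel map. Choose $\varphi_k\in\Prob(R)$ with $\|\varphi_k*\delta_r-\varphi_k\|\to0$ for all $r\in R$, and put
$$\eta_k(z)=\int_R\delta_{\chi(rz)}\,d\varphi_k(r)\in\Prob(Q).$$
These maps are $Q$-equivariant, and $\|\eta_k(rz)-\eta_k(z)\|_1\to0$ uniformly in $z$, for each $r\in R$. Define a bounded sequence in $L^\infty(G^3\times T,\ell^2Q)$ by
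$$F_k(g_0,g_1,g_2,t)=\alpha\big(\eta_k(g_0,t),\eta_k(g_1,t),\eta_k(g_2,t)\big).$$
Any weak$^*$ cluster point $F$ is $Q$-equivariant and factors through $(R\bs G)^3\times T$. For a.e.\ $(h_1,h_2)\in G^2$, the map $f(g,t)=F(g,h_1g,h_2g,t)$ from $\Sigma$ to $\ell^2Q$ is bounded and $Q$-equivariant. It is $R$-invariant because $R$ is normal. The function $\langle f(\cdot),\delta_e\rangle$ is then an $R$-invariant vector of $L^2(\Sigma)$, with squared norm $\int_{Q\bs\Sigma}\|f\|^2<\infty$. As $R$ is not compact, this vector vanishes. Hence $F_k\to0$ weak$^*$.

Fix an absolutely continuous $\psi\in\Prob(G)$ and put
$$\mu_k(q,t)=\int_G\eta_k\big(q(g,q^{-1}t)\big)\,d\psi(g),\qquad\text{so that}\quad\mu_k(aq,at)=a\mu_k(q,t)\text{ for }a\in Q.$$
Writing $\bar q_l$ for $\mu_k(q_l,t)$, define equivariant cochains
\begin{align*}
\alpha_k(q_0,q_1,q_2)&=\int_T\alpha(\bar q_0,\bar q_1,\bar q_2)\,dt,\\
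b_k(q_0,q_1)&=\int_T\big(\alpha(q_0,\bar q_0,\bar q_1)-\alpha(q_0,q_1,\bar q_1)\big)\,dt.
\end{align*}
The cocycle identity for $\alpha$ gives $db_k=\alpha_k-\alpha$, and $\|b_k\|_\infty\leq2\|\alpha\|_\infty$. Each value of $\alpha_k$ is the integral of $F_k$ against a probability density that does not depend on $k$, so it tends weakly to $0$. A pointwise weak cluster point $b$ of $(b_k)$ therefore satisfies $db=-\alpha$. Thus $\Hb(Q,\ell^2Q)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
We use Notation \ref{notation}. By Lemma \ref{lem:radical} and Remark \ref{rem:modify}, we may assume that each $G_i$ has trivial amenable radical. By Theorems \ref{thm:lattice} and \ref{thm:radical}(2), a finite index subgroup $\Lambda'<\Lambda$ has a lattice homomorphism $\rho$ into $G'=\prod_i(L_i\times D_i)$. Here $L_i$ is a connected center-free semisimple Lie group without compact factors, $D_i$ is totally disconnected, and $L_i\times D_i$ has finite index in the noncompact group $G_i$.

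Suppose that some $D_j$ is not compact. Let $O<G'$ be obtained by replacing $D_j$ with a compact open subgroup. Then $O$ is open, commensurated and of infinite index, and it is noncompact as $n\geq2$. The subgroup $\rho^{-1}(O)$ is commensurated. It is infinite, since its image is a lattice in $O$. It has infinite index, since $O$ contains no lattice of $G'$.

If every $D_j$ is compact, then $\Lambda'$ has a lattice homomorphism into $\prod_iL_i$, and every $L_i$ is nontrivial. If the lattice is reducible, then a finite index subgroup of $\Lambda'$ has an infinite normal subgroup of infinite index. Otherwise it is arithmetic by Margulis' theorem \cite{Ma91}. Finally, a lattice in $L_i$ is measure equivalent to $\Gamma_i$. If $\Gamma_i=\F_2$, it has positive first $\ell^2$-Betti number by \cite{Ga02}, which forces $L_i=\PSL_2(\R)$ by \cite{Bo85}.
\end{proof}

\section{Rigidity for irreducible actions and product actions}\label{sec:OE}

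\subsection{Proof of Theorem \ref{D}}
Take the coupling given by the stable orbit equivalence. Pass to $(\Lambda_0,\Omega_0)$, drop the subscript and use Notation \ref{notation}. By Lemma \ref{lem:radical} and Remark \ref{rem:modify}, we may assume that each $G_i$ has trivial amenable radical. By Theorem \ref{thm:lattice}, $\rho$ is a lattice homomorphism.

The map $X\to G_i\bs W_i$ is $\Gamma_\hi$-invariant, hence constant. So $m_i$ is concentrated on one $G_i$-orbit. The map $w\mapsto\Stab_{G_i}(w)$ is $\Gamma_i$-invariant and $G_i$-equivariant. By Proposition \ref{prop:model}(2), it sends $p_im_i$ to a finite conjugation invariant measure on the compact subgroups of $G_i$. By Theorem \ref{thm:radical}(1), the orbit is free. We may therefore take $W_i=G_i$, with $m_i$ a Haar measure.

The action of $\Gamma_i$ commutes with left translations, so it has the form $g\mapsto g\pi_i(\gamma)^{-1}$ for a homomorphism $\pi_i:\Gamma_i\to G_i$, and
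$$\sum_{\gamma\in\Gamma_i}p_i(g\pi_i(\gamma)^{-1})=1\quad\text{for a.e.\ }g.$$
Let $L,M\subset G_i$ be compact with $\int_Mp_i>0$. Integrating over $ML$ gives $|\pi_i^{-1}(L)|\int_Mp_i\leq m_i(ML)$. So $\pi_i$ has finite kernel and discrete image. Since $p_i$ is integrable, the image is a lattice.

Put $\pi=\prod_i\pi_i$ and $\Psi(\omega)=\Phi(\omega)^{-1}$. Then
\begin{equation}\label{eq:Psi}
\Psi(\gamma\lambda\omega)=\pi(\gamma)\Psi(\omega)\rho(\lambda)^{-1}.
\end{equation}
Hence $f(\Lambda\omega)=\Psi(\omega)\rho(\Lambda)$ defines a $\Gamma$-equivariant map $X\to G/\rho(\Lambda)$. The map $\omega\mapsto(\Lambda\omega,\Psi(\omega))$ is an equivariant bijection from $\ker\rho\bs\Omega$ onto $\{(x,g)\mid f(x)=g\rho(\Lambda)\}$. It preserves the measures, both of which are given by counting along the fibers over $X$. Taking the quotient by $\Gamma$ ends the proof. \hfill$\square$

\subsection{A criterion for discreteness}
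The next two lemmas will show that in certain cases $G$ is discrete modulo a compact normal subgroup.

\begin{lem}\label{lem:joining}
In the setting of Notation \ref{notation}, there are continuous homomorphisms from the groups $G_i$ to compact groups whose kernels $J_i$ have the following property: the measure $\Phi_*m$ on $W$ is $\sigma$-finite and invariant under $J=\prod_iJ_i$.
\end{lem}
\begin{proof}
For a bounded $\Gamma_i$-invariant Borel function $h$ on $W_i$, we view $h\circ\Phi_i$ as a function on $Y$. Let $\cH_i\subset L^2(Y)$ be the closure of the space of these functions. By Proposition \ref{prop:model}(2), translation of $h$ defines a continuous unitary representation of $G_i$ on $\cH_i$, which extends that of $\Lambda$. Let $J_i$ be the kernel of its restriction to the almost periodic subspace. Since $\rho_i(\Lambda)$ is dense, this subspace is the same for $\Lambda$ and for $G_i$.

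Fix $i$. Let $\cK\subset L^2(Y)$ be the closed span of the products $\prod_{j\neq i}h_j\circ\Phi_j$, with $h_j$ as above. Let $L$ be the closure of the image of $\Lambda$ in $G_\hi$. If $\rho_j(\lambda_k)\to e$ for all $j\neq i$, then $\lambda_k\to1$ strongly on $\cK$. So the representation of $\Lambda$ on $\cK$ extends continuously to $L$.

Let $P:\cH_i\to\cK$ be the restriction of the orthogonal projection. It is $\Lambda$-equivariant. For $\xi\in\cH_i$, the map $(g,l)\mapsto lPg^{-1}\xi$ is a continuous $L$-equivariant map from $(G_i\times L)/\rho(\Lambda)$ to $\cK$. By Theorem \ref{thm:lattice}, its domain has a finite invariant measure of full support. By Lemma \ref{lem:support}, $P\xi$ is almost periodic, and hence so is $P^*P\xi$. It follows that $P$ vanishes on the orthogonal complement of the almost periodic subspace. Thus $Pg=P$ for $g\in J_i$. In other words, the integral
\begin{equation}\label{eq:joining}
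\int_Y\prod_{j=1}^nh_j\circ\Phi_j\,dm
\end{equation}
does not change when $h_i$ is translated by an element of $J_i$. By monotone convergence, the same holds for all $\Gamma_j$-invariant Borel functions $h_j:W_j\to[0,\infty]$.

For Borel sets $B_j\subset W_j$, the measure $\Phi_*m(\prod_jB_j)$ equals \eqref{eq:joining} with $h_j=\sum_{\gamma\in\Gamma_j}1_{\gamma B_j}$. It is finite if $B_j=\{p_j>\eps\}$, since then $h_j\leq1/\eps$ a.e. So $W$ is covered by countably many rectangles of finite measure, and $J_i$ preserves the measure of every rectangle. The lemma follows.
\end{proof}

The first half of the next proof is a classical argument, see \cite{GM71}.

\begin{lem}\label{lem:SIN}
Let $H$ be a compactly generated locally compact group that contains a lattice $\Delta$ with finite FC-center. Suppose that there is a continuous homomorphism $\theta$ from $H$ to a compact group with discrete kernel. Then $H$ has a compact open normal subgroup.
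\end{lem}
\begin{proof}
Let $S$ be a compact symmetric generating set, and let $V$ be a compact symmetric neighborhood of $e$ with $V\cap\ker\theta=\{e\}$. The compact set $\big(\bigcup_{s\in S}sVs^{-1}\big)\setminus{\rm int}(V)$ misses $\ker\theta$. So its image misses a symmetric conjugation invariant neighborhood $U$ of the identity in the compact group. Then $V_0=V\cap\theta^{-1}(U)$ is invariant under conjugation by $S$, and hence by $H$.

The subgroup $O=\bigcup_kV_0^k$ is open and normal. The sets $\Delta\cap V_0^k$ are finite and invariant under conjugation by $\Delta$. So $\Delta\cap O$ lies in the FC-center of $\Delta$ and is finite. As it is a lattice in $O$, the group $O$ is compact.
\end{proof}

\subsection{Proof of Corollary \ref{E}}
We keep the setting of the proof of Theorem \ref{D}, and first show that $G$ is discrete. This is immediate under (1), so assume (2).

Let $J$ be given by Lemma \ref{lem:joining}. It is a closed normal subgroup of the unimodular group $G$, so it is unimodular. The $\sigma$-finite left $J$-invariant measure $\Phi_*m$ on $G$ is an integral of Haar measures on cosets of $J$, and is therefore also right $J$-invariant. Let $\mu'$ be the image of the measure on $X$ under the map $X\to\rho(\Lambda)\bs G$ induced by $\Phi$. It is proportional to the quotient of $\Phi_*m$ by $\rho(\Lambda)$. So it is invariant under right translation by $\pi(\Gamma)J$, and hence by the closure $H$ of this group.

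Every $\xi\in L^2(\mu')\subset L^2(X)$ is almost periodic for $\Gamma$. So the closure of its $\Gamma$-orbit carries a $\Gamma$-invariant probability measure of full support. Averaging over $H/\pi(\Gamma)$ gives an $H$-invariant probability measure on $L^2(\mu')$ whose support contains $\xi$. By Lemma \ref{lem:support}, the image of $H$ in $\cU(L^2(\mu'))$ is relatively compact. The kernel fixes every point in the support of $\mu'$. It thus lies in a conjugate of $\rho(\Lambda)$ and is discrete.

The lattice $\pi(\Gamma)$ is finitely generated. It has finite FC-center, by Lemma \ref{lem:radical} applied to the discrete groups $\pi_i(\Gamma_i)$. By Lemma \ref{lem:SIN}, $H$ has a compact open normal subgroup $O$. The map $g\pi(\Gamma)\mapsto gOg^{-1}$ and Theorem \ref{thm:radical}(1) show that $O$ is trivial. So $H$ is discrete, and so is $J$. Now Lemma \ref{lem:SIN} applies to $G$ itself. Since $G$ has trivial amenable radical, it is discrete.

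In both cases, after conjugating $\rho$ and translating $\Psi$, we may assume that $\Omega'=\Psi^{-1}(e)$ is not null. By \eqref{eq:Psi} and ergodicity, $\Omega$ is induced from the action of $\{(\gamma,\lambda)\mid\pi(\gamma)=\rho(\lambda)\}$ on $\Omega'$. Let $\Delta=\pi(\Gamma)\cap\rho(\Lambda)$, which has finite index in $G$. Then $X$ is induced from $\pi^{-1}(\Delta)\actson\ker\rho\bs\Omega'$, and $Y$ is induced from $\rho^{-1}(\Delta)\actson\ker\pi\bs\Omega'$. Modulo $\ker\pi$ and $\ker\rho$, respectively, both actions become $\Delta\actson(\ker\pi\times\ker\rho)\bs\Omega'$. This is a virtual conjugacy.

If the $\Gamma_i$ are hyperbolic, then $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy, by Popa and Vaes \cite{PV14}. A stable isomorphism of the crossed products therefore gives a stable orbit equivalence. \hfill$\square$

\subsection{Proof of Theorem \ref{F}}
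Finite index subgroups of $\Lambda$ are finitely generated and i.c.c. So we may use Notation \ref{notation}, with faithful models and with $X=\prod_iX_i$. By Remark \ref{rem:modify}, we may assume that $W_i$ has a $G_i$-invariant coordinate in $X_i$, and that this coordinate of $\Phi_i(\omega)$ is the $i$-th coordinate of $\Lambda\omega\in X$. As $\Lambda$ is i.c.c., $\rho$ is injective.

\medskip
{\bf Step 1.} {\it The groups $J_i$ from Lemma \ref{lem:joining} are discrete.}
\medskip

An element $g\in J_i$ preserves $\Phi_*m$, so $g\Phi(\omega)\in\Phi(\Omega)$ for a.e.\ $\omega$. It also preserves the coordinate in $X$, which determines the $\Lambda$-orbit of $\omega$. Hence $g\Phi(\omega)\in\rho(\Lambda)\Phi(\omega)$ a.e. By Fubini's theorem, for a.e.\ $\omega$, countably many cosets of the compact group
$$K(\omega)=J_i\cap\Stab_{G_i}(\Phi_i(\omega))$$
cover a conull subset of $J_i$. So $K(\omega)$ has positive Haar measure in $J_i$ and is open.

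The group $J_i$ has only countably many compact open subgroups. The map $K$ descends to a $\Lambda$-equivariant map on the ergodic finite measure space $Y$, so it takes finitely many values. Their intersection is an open subgroup of $J_i$ that acts trivially $m_i$-a.e. It is trivial by faithfulness.

\medskip
{\bf Step 2.} {\it We may assume that each $G_i$ is discrete and i.c.c.}
\medskip

By Step 1 and Lemma \ref{lem:SIN}, $G$ has a compact open normal subgroup. Dividing each $G_i$ by its projection, as in Remark \ref{rem:modify}, we may assume that $G_i$ is discrete. Then $\Lambda$ is a finite index subgroup of $G$ that surjects onto each $G_i$. The group $\prod_i(\Lambda\cap G_i)$ has finite index in $\Lambda$, so each $\Lambda\cap G_i$ is i.c.c. The FC-center of $G_i$ meets this finite index subgroup trivially, so it is finite. Dividing by it makes $G_i$ an i.c.c.\ group. The homomorphism $\rho$ still has finite kernel, so it is still injective.

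\medskip
{\bf Step 3.} {\it Conclusion.}
\medskip

The stabilizer of $\Phi_i(\omega)$ gives a $\Lambda$-equivariant map from $Y$ to the countable set of finite subgroups of $G_i$. Almost every value has finitely many conjugates, and is therefore trivial. The map $X\to G_i\bs W_i$ is $\Gamma_\hi$-invariant, so it depends only on the coordinate in $X_i$. Let $\Omega_i\subset W_i$ be the union of the orbits selected by this map. After discarding a null set, each fiber of $\Omega_i\to X_i$ is a single free $G_i$-orbit. We equip $\Omega_i$ with the measure given by counting along these fibers. It is invariant and ergodic under $\Gamma_i\times G_i$.

The map $\Phi:\Omega\to\prod_i\Omega_i$ covers the identity of $X$ and is injective on each fiber. Up to normalization, it identifies $\Omega$ with a $\Gamma\times\Lambda$-invariant subset of $\prod_i\Omega_i$ of positive measure.

The subgroup $\Lambda\cap G_i$ is normal and of finite index in $G_i$. So $\Gamma_i\times(\Lambda\cap G_i)$ has finitely many ergodic components on $\Omega_i$, and $G_i$ permutes them transitively. The products of these components are ergodic under $\Gamma\times\prod_i(\Lambda\cap G_i)$. Hence one such product $\Omega'=\prod_i\Omega_i'$ is contained in $\Omega$. Let $\Lambda_i<G_i$ be the stabilizer of $\Omega_i'$.

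Each fiber of $\Omega'\to X$ is an orbit of $\prod_i\Lambda_i$, and it lies in a single $\Lambda$-orbit. Since $G$ acts freely, this gives $\prod_i\Lambda_i\subset\Lambda$. Two $\Lambda$-translates of $\Omega'$ are equal or disjoint, and together they cover $\Omega$ by ergodicity. So $\Omega$ is induced from the action of $\Gamma\times\prod_i\Lambda_i$ on $\Omega'$.

The group $\Gamma_i$ has a fundamental domain in $\Omega'$, and a generic section of it is a fundamental domain in $\Omega_i'$. Put $Y_i=\Gamma_i\bs\Omega_i'$. Then $\prod_iY_i=\Gamma\bs\Omega'\subset Y$, so each $Y_i$ has finite measure, and $\Lambda\actson Y$ is induced from $\prod_i\Lambda_i\actson\prod_iY_i$. The actions $\Lambda_i\actson Y_i$ are free because $\Lambda\actson Y$ is. Finally, $\Omega_i'$ is an ergodic coupling of $\Gamma_i$ and $\Lambda_i$ with quotients $X_i$ and $Y_i$. Hence $\Gamma_i\actson X_i$ and $\Lambda_i\actson Y_i$ are stably orbit equivalent. \hfill$\square$

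\begin{thebibliography}{GITD19}

\bibitem[AEG94]{AEG94} S. Adams, G. Elliott and T. Giordano, \emph{Amenable actions of groups}, Trans. Amer. Math. Soc. \textbf{344} (1994).

\bibitem[BDL16]{BDL16} U. Bader, B. Duchesne and J. L\'ecureux, \emph{Amenable invariant random subgroups}, Israel J. Math. \textbf{213} (2016).

\bibitem[BFS13]{BFS13} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. \textbf{194} (2013).

\bibitem[BFS20]{BFS20} U. Bader, A. Furman and R. Sauer, \emph{Lattice envelopes}, Duke Math. J. \textbf{169} (2020).

\bibitem[Bo85]{Bo85} A. Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10} (1985).

\bibitem[BO08]{BO08} N. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

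\bibitem[BM02]{BM02} M. Burger and N. Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem[BM00]{BM00} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{92} (2000).

\bibitem[DD25]{DD25} C. Ding and D. Drimbe, \emph{Relative solidity for biexact groups in measure equivalence}, arXiv preprint, 2025.

\bibitem[Dr20]{Dr20} D. Drimbe, \emph{Orbit equivalence rigidity for product actions}, Comm. Math. Phys. \textbf{379} (2020).

\bibitem[Dr23]{Dr23} D. Drimbe, \emph{Measure equivalence rigidity via s-malleable deformations}, Compos. Math. \textbf{159} (2023).

\bibitem[DHI19]{DHI19} D. Drimbe, D. Hoff and A. Ioana, \emph{Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. \textbf{757} (2019).

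\bibitem[Fu99a]{Fu99a} A. Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. \textbf{150} (1999).

\bibitem[Fu99b]{Fu99b} A. Furman, \emph{Orbit equivalence rigidity}, Ann. of Math. \textbf{150} (1999).

\bibitem[Ga02]{Ga02} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002).

\bibitem[GITD19]{GITD19} D. Gaboriau, A. Ioana and R. Tucker-Drob, \emph{Cocycle superrigidity for translation actions of product groups}, Amer. J. Math. \textbf{141} (2019).

\bibitem[Gr93]{Gr93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem[GM71]{GM71} S. Grosser and M. Moskowitz, \emph{Compactness conditions in topological groups}, J. Reine Angew. Math. \textbf{246} (1971).

\bibitem[Ha08]{Ha08} U. Hamenst\"adt, \emph{Bounded cohomology and isometry groups of hyperbolic spaces}, J. Eur. Math. Soc. \textbf{10} (2008).

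\bibitem[Hr12]{Hr12} E. Hrushovski, \emph{Stable group theory and approximate subgroups}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem[HO13]{HO13} M. Hull and D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. \textbf{13} (2013).

\bibitem[Ki10]{Ki10} Y. Kida, \emph{Measure equivalence rigidity of the mapping class group}, Ann. of Math. \textbf{171} (2010).

\bibitem[KL09]{KL09} B. Kleiner and B. Leeb, \emph{Induced quasi-actions: a remark}, Proc. Amer. Math. Soc. \textbf{137} (2009).

\bibitem[Ma64]{Ma64} G. Mackey, \emph{Ergodic transformation groups with a pure point spectrum}, Illinois J. Math. \textbf{8} (1964).

\bibitem[Mar22]{Mar22} A. Margolis, \emph{Discretisable quasi-actions I: topological completions and hyperbolicity}, arXiv preprint, 2022.

\bibitem[Ma91]{Ma91} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

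\bibitem[MS06]{MS06} N. Monod and Y. Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. \textbf{164} (2006).

\bibitem[PV14]{PV14} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. \textbf{694} (2014).

\bibitem[Sa09]{Sa09} H. Sako, \emph{Measure equivalence rigidity and bi-exactness of groups}, J. Funct. Anal. \textbf{257} (2009).

\bibitem[Sc80]{Sc80} G. Schlichting, \emph{Operationen mit periodischen Stabilisatoren}, Arch. Math. \textbf{34} (1980).

\end{thebibliography}

\end{document}
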